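\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bB}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Exact current-vortex sheets]{Exact current-vortex sheets near the onset of instability:\\ validity of the amplitude equation\\ and breakdown in finite time}
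\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study current-vortex sheets in 2D ideal incompressible magneto-hydrodynamics around a planar sheet that is linearly stable with a small margin $\eps$. We prove that the amplitude equation of Hunter and Thoo describes exact solutions on the time scale $\eps^{-1/2}$, with an error $O(\eps^{3/2})$ in the position of the front, up to a transversal loss of hyperbolicity. We deduce that an open set of smooth perturbations of size $\eps^{3/2}$ drives the sheet to the Kelvin--Helmholtz threshold in finite time. The solution is $C^\infty$ up to and including that time, and for generic data in this set it has no continuation in $H^4$. The exponent $3/2$ is sharp on this time scale.
\end{abstract}

\maketitle

\section{Introduction and main results}

An ideal incompressible plasma of unit density, with velocity $\bu$, magnetic field $\bB$ and total pressure $q$, obeys the equations of magneto-hydrodynamics (MHD)
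\begin{equation}\label{mhd}
\begin{cases}
\partial_t\bu+\bu\cdot\nabla\bu-\bB\cdot\nabla\bB+\nabla q=0,\\
\partial_t\bB+\bu\cdot\nabla\bB-\bB\cdot\nabla\bu=0,\\
\dv\bu=\dv\bB=0.
\end{cases}
\end{equation}
We take $(x,y)\in\T\times\R$, where $\T=\R/2\pi\mathbb Z$. A \emph{current-vortex sheet} solves \eqref{mhd} in the regions $\Omega^\pm(t)$ above and below a front $\Gamma(t)=\{y=f(t,x)\}$, and satisfies
\begin{equation}\label{bc}
f_t=\bu^\pm\cdot N,\qquad \bB^\pm\cdot N=0,\qquad q^+=q^-\qquad\text{on }\Gamma(t),
\end{equation}
with $N=(-f_x,1)$. Let $u^\pm$, $b^\pm$ be the horizontal components of the traces of $\bu^\pm$, $\bB^\pm$. The stability condition of Syrovatskii and Axford \cite{Sy,Ax} is
\begin{equation}\label{syr}
a:=\tfrac12\big((b^+)^2+(b^-)^2\big)-\tfrac14(u^+-u^-)^2>0 .
\end{equation}
A planar sheet with $a<0$ suffers the Kelvin--Helmholtz instability.

We perturb the planar sheet $f=0$, $\bu^\pm=U^\pm e_1$, $\bB^\pm=B^\pm e_1$, with $|B^+|\ne|B^-|$. After a Galilean transformation, a reflection and a change of the unit of time, we may assume
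\begin{equation}\label{state}
U^\pm=\pm U,\qquad (B^-)^2-(B^+)^2=2,\qquad \tfrac12\big((B^+)^2+(B^-)^2\big)-U^2=\eps\mu .
\end{equation}
Here $\mu>0$ is fixed, $B^+$ ranges in a fixed bounded set, and $\eps>0$ is small. So the planar sheet is strictly stable, but close to the threshold.

In this regime Hunter and Thoo \cite{HT} obtained the formal expansion
\begin{equation}\label{exp}
f(t,x)=\eps\vphi(\tau,x)+O(\eps^{3/2}),\qquad\tau=\eps^{1/2}t,
\end{equation}
where the amplitude solves
\begin{equation}\label{HT}
\vphi_{\tau\tau}-\mu\vphi_{xx}=\Big(\tfrac12\HH[\phi^2]_{xx}+\phi\vphi_{xx}\Big)_x,\qquad\phi=\HH[\vphi],
\end{equation}
and $\HH$ is the Hilbert transform. Equation \eqref{HT} is hyperbolic where $\mu-2\phi_x>0$ and elliptic where $\mu-2\phi_x<0$. This predicts that a linearly stable sheet can destabilize itself. Morando, Secchi and Trebeschi proved that \eqref{HT} is locally well posed in the hyperbolic regime \cite{MST1,MST2,MST3}. Their results concern the amplitude equation only.

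For the exact problem, a priori estimates were obtained in \cite{CMST}, and local well-posedness in three dimensions by Sun, Wang and Zhang \cite{SWZ} and Liu and Xin \cite{LX}. Cai and Lei \cite{CL} constructed global solutions in a planar strip near a uniform magnetic field. Weakly nonlinear surface waves away from the threshold are studied in \cite{AH,PC}. All these works require a fixed positive margin of stability. To our knowledge, it was not known whether exact solutions follow \eqref{exp}, nor whether the predicted destabilization takes place for \eqref{mhd}, \eqref{bc}. We answer both questions.

To state the results, we flatten the front by
\[
y=z+\eta,\qquad \eta=e^{-|z||D|}f,\qquad |D|=\HH\partial_x,
\]
and regard the fields as functions of $(x,z)$. The mean of $f$ is conserved, and we take it to be zero. Let $H^s_0$ be the space of functions of $H^s(\T)$ with zero mean. Let $\cH^k$ be the space of functions $\theta$ on $\T\times\R_+$ or $\T\times\R_-$ such that $e^{|z|/2}\theta\in H^k$. A sheet is \emph{of class $m$} on a time interval if $\sup|\eta_z|<1$ and
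\[
f\in C(H_0^{m+1/2})\cap C^1(H_0^{m-1/2}),\qquad \bu^\pm-U^\pm e_1,\ \bB^\pm-B^\pm e_1\in C(\cH^m)\cap C^1(\cH^{m-1}).
\]
It is \emph{smooth} if it is of class $m$ for every $m$.

Let $\omega$ collect the four functions $\curl(\bu^\pm+\sigma\bB^\pm)$, $\sigma=\pm1$. For small $f$, the triple $(f,f_t,\omega)$ can be prescribed freely at a given time, and it determines the fields (Section \ref{s:red}). We therefore describe a sheet by
\begin{equation}\label{W}
W=(\vphi,\psi,\xi):=(\eps^{-1}f,\ \eps^{-3/2}f_t,\ \eps^{-3/2}\omega),
\end{equation}
viewed as a function of $\tau$ with values in
\[
X^m:=H_0^{m+1/2}\times H_0^{m-1/2}\times(\cH^{m-1})^4 .
\]
The norm of $X^m$ is $\|\cdot\|_m$. The initial value of $W$ is denoted by $W_\ini$, and belongs to the Fr\'echet space $X^\infty=\bigcap_mX^m$. For a solution $\vphi^0$ of \eqref{HT} we write $\fa^0:=\mu-2|D|\vphi^0$.

\begin{theorem}[Validity of the amplitude equation]\label{T1}
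Let $\vphi^0\in C^\infty([0,T]\times\T)$ be a solution of \eqref{HT} with zero mean and $\fa^0>0$. Let $W^0_\ini=(\vphi^0(0),\vphi^0_\tau(0),\xi^0)\in X^\infty$, with $\xi^0$ arbitrary. There are $\eps_0,\delta_0>0$ such that, for $\eps\le\eps_0$ and every $W_\ini$ in
\begin{equation}\label{O}
\mathcal O:=\{W\in X^\infty:\ \|W-W^0_\ini\|_5<\delta_0\},
\end{equation}
problem \eqref{mhd}, \eqref{bc} has a unique smooth solution on $[0,T/\sqrt\eps]$. It satisfies \eqref{syr} and, for all $m\ge5$ and $\tau\le T$,
\begin{equation}\label{err}
\|\vphi-\vphi^0\|_{H^{m-1/2}}+\|\vphi_\tau-\vphi^0_\tau\|_{H^{m-3/2}}\le C_m\big(\sqrt\eps+\|W_\ini-W^0_\ini\|_m\big),
\end{equation}
with $C_m$ independent of $\eps$ and $W_\ini$.
\end{theorem}

For $W_\ini=W^0_\ini$, this proves \eqref{exp} in every Sobolev norm. Next, we say that a solution $\vphi^0\in C^\infty([0,T]\times\T)$ of \eqref{HT}, with zero mean, \emph{loses hyperbolicity transversally} at $T>0$ if
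\begin{equation}\label{trans}
\fa^0>0\ \text{ for }\tau<T,\qquad\min_\T\fa^0(T,\cdot)=0,\qquad\fa^0_\tau<0\ \text{ at the zeros of }\fa^0 .
\end{equation}

\begin{theorem}[Breakdown in finite time]\label{T2}
Assume \eqref{trans}, and let $W^0_\ini=(\vphi^0(0),\vphi^0_\tau(0),0)$. There are $\eps_0,\delta_0>0$ such that the following holds for $\eps\le\eps_0$, with $\mathcal O$ as in \eqref{O}.
\begin{itemize}
\item[(1)] For every $W_\ini\in\mathcal O$ there is a time $T_\eps$, with
\[
|\sqrt\eps\,T_\eps-T|\le C\big(\sqrt\eps+\|W_\ini-W^0_\ini\|_5\big),
\]
such that \eqref{mhd}, \eqref{bc} has a unique smooth solution on the closed interval $[0,T_\eps]$, with $a>0$ for $t<T_\eps$ and $\min_\T a(T_\eps,\cdot)=0$. Estimate \eqref{err} holds for $\tau\le\min\{T,\sqrt\eps\,T_\eps\}$.
\item[(2)] For all $W_\ini$ in a residual, hence dense, subset of $\mathcal O$, this solution has no continuation of class $4$ to any interval $[0,T_\eps+\vartheta]$, $\vartheta>0$.
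\end{itemize}
\end{theorem}

The last theorem shows that \eqref{trans} does occur, and finds the size of the perturbations that cause the transition.

\begin{theorem}[Transition threshold]\label{T3}
\begin{itemize}
\item[(1)] There are $\eps_0,\delta_0,c>0$ such that, if $\eps\le\eps_0$, $W_\ini\in X^\infty$ and $\|W_\ini\|_4\le\delta\le\delta_0$, then the sheet is smooth and satisfies $a\ge\eps\mu/2$ for $0\le t\le c/(\delta\sqrt\eps)$.
\item[(2)] Let $\psi^0\in C^\infty(\T)$ be nonzero, with zero mean. For all large $A$, the solution of \eqref{HT} with data $(0,A\psi^0)$ loses hyperbolicity transversally, at a time
\[
T=\frac{\mu}{2A\max|D|\psi^0}\big(1+O(A^{-2})\big).
\]
\end{itemize}
\end{theorem}

\begin{remark}\rm
For $\psi^0=\cos x$, the datum $W_\ini=(0,A\psi^0,0)$ is
\[
f=0,\qquad\bB^\pm=B^\pm e_1,\qquad\bu^\pm=U^\pm e_1+A\eps^{3/2}e^{-|y|}(\pm\sin x,\cos x).
\]
Thus perturbations of size $\eps^{3/2}$, much smaller than the margin $\eps\mu$, destroy the sheet in a time of order $\eps^{-1/2}$. By Theorem \ref{T3}(1), perturbations of size $o(\eps^{3/2})$ cannot do so on this time scale. We make no claim about the later fate of the smaller perturbations, about the exceptional data in Theorem \ref{T2}(2), or about continuation as a weak solution.
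\end{remark}

We borrow from \cite{SWZ}, and from its planar version in \cite{CL}, the idea of coupling a second order equation for the front with transport equations for $\omega$. There are two further difficulties. First, Alfv\'en waves travel at speed $\eps^{-1/2}$ in the slow time, and could make $a/\eps$ oscillate. They do not, because the source of $\omega$ vanishes at leading order. Second, the energy degenerates at the transition. We replace the positivity of $a$ by a one-sided bound on its time derivative, in the spirit of Oleinik's condition for weakly hyperbolic equations \cite{Ol}, and add a weight of Carleman type. The resulting inequality (Proposition \ref{P:one}) is uniform in $\eps$ and still holds shortly after the transition. It yields both the convergence and the nonexistence. For local equations, instability at a loss of hyperbolicity is studied by other methods in \cite{Me,LMX,LNT}, and degeneration without blow-up in \cite{Sp}.

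Section \ref{s:pre} collects the tools. Section \ref{s:red} reduces the problem to a system that contains \eqref{HT} as its limit. Energy estimates and local existence are in Section \ref{s:lin}, and the three theorems are proved in Section \ref{s:nl}. Appendix \ref{s:app} contains two elliptic estimates.

\section{Preliminary results and basic tools}\label{s:pre}

\subsection{Notations}
The operators $\nabla$, $\nabla^\perp=(-\partial_y,\partial_x)$, $\dv$, $\curl$ and $\Delta$ refer to the physical variables, while $\bar\nabla=(\partial_x,\partial_z)$. We write $\|\cdot\|$ for the norm of $L^2(\T)$, $\Pi$ for the projection that removes the mean, $[\,\cdot\,;\cdot\,]$ for a commutator, and $\mathbf t=(1,f_x)$. The Hilbert transform has symbol $-i\,\mathrm{sgn}\,k$ and kernel $\frac1{2\pi}\cot\frac{x-x'}2$. For functions with zero mean,
\begin{equation}\label{cotlar}
\HH\big[\theta_1\theta_2-\HH[\theta_1]\HH[\theta_2]\big]=\theta_1\HH[\theta_2]+\theta_2\HH[\theta_1].
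\end{equation}

We use freely the trace theorem, Moser's inequalities for products and compositions, and the following commutator estimates, valid for $s\ge1$ and $|\alpha|\le k$:
\begin{align}
\|[|D|^s;\theta_1]\partial_x\theta_2\|&\le C\big(\|\theta_1\|_{H^{5/2}}\|\theta_2\|_{H^s}+\|\theta_1\|_{H^s}\|\theta_2\|_{H^{5/2}}\big),\label{c1}\\
\|[\bar\nabla^\alpha;\theta_1]\bar\nabla\theta_2\|_{\cH^0}&\le C\big(\|\bar\nabla\theta_1\|_{L^\infty}\|\theta_2\|_{\cH^k}+\|\theta_1\|_{\cH^{k+1}}\|\theta_2\|_{L^\infty}\big).\label{c2}
\end{align}
The first follows from Young's inequality for Fourier series. The weighted inequalities follow from the usual ones on the cylinders $j\le|z|\le j+1$, by summation. Note also that $e^{-|z||D|}$ maps $H_0^{k-1/2}$ boundedly into $\cH^k$.

\subsection{Tame maps}
We complexify the spaces when convenient. Let $(Y^m)_{m\ge3}$ be a scale of Banach spaces, and let $\mathcal B$ be a ball about the origin of $X^3$. We call a map $F$ \emph{tame} if, for every $m\ge3$, it is holomorphic from $\mathcal B\cap X^m$ to $Y^m$ and $\|F(W)\|_{Y^m}\le C_m(1+\|W\|_m)$. The ball does not depend on $m$.

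\begin{lemma}\label{L:cauchy}
Let $F$ be holomorphic on $\{\|W\|_3<M+1\}\cap X^m$, with $\|F(W)\|_{Y^m}\le\kappa(1+\|W\|_m)$. Then, for $\|W\|_3\le M$,
\[
\|dF(W)V\|_{Y^m}\le2\kappa\big(\|V\|_m+\|W\|_m\|V\|_3\big).
\]
\end{lemma}

\begin{proof}
Apply Cauchy's estimate to $\zeta\mapsto F(W+\zeta V)$ on the disc of radius $\min\{1/\|V\|_3,\ (1+\|W\|_m)/\|V\|_m\}$, where it is bounded by $2\kappa(1+\|W\|_m)$.
\end{proof}

\subsection{Two elliptic problems}
In this subsection $m\ge3$, $f\in H_0^{m+1/2}$ and $\|f\|_{H^{7/2}}<\rho$, where $\rho$ is a small absolute constant. For complex $f$, equations are understood in the variables $(x,z)$. Define
\[
\cK_fn=-\frac1\pi\partial_x\int_\T\Theta_f(x,x')\,n(x')\,dx',\qquad
\Theta_f=\arctan\Big(\cot\frac{x-x'}2\,\tanh\frac{f(x)-f(x')}2\Big).
\]
The next two lemmas are proved in Appendix \ref{s:app}.

\begin{lemma}\label{L:dir}
For $\theta\in\cH^{m-1}$ and $\theta_0\in H^{m+1/2}$, the problem $\Delta\Psi=\theta$ in $\Omega^\pm$, $\Psi=\theta_0$ on $\Gamma$, has a unique solution $\Psi\in\mathbb C+\cH^{m+1}$. The solution operator is holomorphic in $f$, and
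\[
\|\bar\nabla\Psi\|_{\cH^m}\le C_m\big(d_m+\|f\|_{H^{m+1/2}}\,d_3\big),\qquad d_m:=\|\theta\|_{\cH^{m-1}}+\|\theta_0\|_{H^{m+1/2}} .
\]
\end{lemma}

\begin{lemma}\label{L:K}
The operator $\cK_f:H^1\to H^{m-1/2}$ is holomorphic in $f$, with norm at most $C_m\|f\|_{H^{m+1/2}}$. Its part of degree one in $f$ is $-\partial_x[f;\HH]$.
\end{lemma}

Call a vector field \emph{harmonic} if its divergence and curl vanish. An exponentially decaying harmonic field in $\Omega^\pm$ has zero flux through $\Gamma$. If its normal trace vanishes, so does the field: its stream function is bounded, harmonic and constant on $\Gamma$.

\begin{lemma}\label{L:jump}
Let $f$ be real, let $P^\pm\in\cH^3$ be harmonic fields in $\Omega^\pm$, and put $n^\pm=P^\pm\cdot N$ on $\Gamma$. Then $P^+\cdot\mathbf t=P^-\cdot\mathbf t$ on $\Gamma$ if and only if $n^++n^-=\cK_f(n^+-n^-)$.
\end{lemma}

\begin{proof}
Put $n=n^+-n^-$ and $\zeta(x)=x+if(x)$, and define a harmonic field $\tilde P$ off $\Gamma$ by
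\[
\tilde P_1-i\tilde P_2=\frac1{4\pi}\int_\T\cot\frac{x+iy-\zeta(x')}2\,n(x')\,dx'.
\]
It decays exponentially, because $n$ has zero mean. On $\Gamma$ we have $\zeta_x(\tilde P_1-i\tilde P_2)=\tilde P\cdot\mathbf t-i\tilde P\cdot N$. Moreover, $\Theta_f$ is the argument of $\sin\frac{\zeta(x)-\zeta(x')}2/\sin\frac{x-x'}2$. The Plemelj formulas therefore show that $\tilde P\cdot\mathbf t$ is continuous across $\Gamma$, and that $\tilde P^\pm\cdot N=\frac12(\cK_fn\pm n)$.

If $P\cdot\mathbf t$ is continuous across $\Gamma$, then so is $P-\tilde P$. This difference vanishes by the theorems of Morera and Liouville, and the identity follows. Conversely, if the identity holds, then $P$ and $\tilde P$ have the same normal traces, and so they coincide.
\end{proof}

\section{An equivalent formulation of the problem}\label{s:red}

\subsection{The front and the vorticities}
We omit the superscript $\pm$ when possible. For $\sigma=\pm1$, let $Z_\sigma=\bu+\sigma\bB$ be the Els\"asser fields, and let $c_\sigma^\pm=U^\pm+\sigma B^\pm$. Given $(f,g,\omega)\in X^m$ with $\|f\|_{H^{7/2}}<\rho$, Lemma \ref{L:dir} defines
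\begin{equation}\label{Z}
Z_\sigma=c_\sigma e_1+\nabla^\perp\Psi_\sigma,\qquad\Delta\Psi_\sigma=\omega_\sigma,\qquad\Psi_\sigma|_\Gamma=\partial_x^{-1}g+c_\sigma f .
\end{equation}
This is the only field in $c_\sigma e_1+\cH^m$ with $\dv Z_\sigma=0$, $\curl Z_\sigma=\omega_\sigma$ and $Z_\sigma\cdot N=g$ on $\Gamma$. In particular $u^\pm$, $b^\pm$, $a$ and $\bar u:=\frac12(u^++u^-)$ are functions of $(f,g,\omega)$.

Put $\varrho=\sum_{i,k}\partial_iZ_{1,k}\,\partial_kZ_{-1,i}$, where the second index denotes the component. Let $\pi^\pm$ solve $\Delta\pi^\pm=\varrho^\pm$, $\pi^\pm|_\Gamma=0$, and set
\begin{gather}
r^\pm=N\cdot\nabla\pi^\pm|_\Gamma,\qquad\ell^\pm=2u^\pm g_x+\big((u^\pm)^2-(b^\pm)^2\big)f_{xx},\notag\\
F=\tfrac12(r^++r^-)+\tfrac12\cK_f(\ell^+-\ell^--r^++r^-).\label{F}
\end{gather}
Finally, define
\begin{gather*}
Q_\sigma=\sum_i\big(\partial_2Z_{-\sigma,i}\,\partial_iZ_{\sigma,1}-\partial_1Z_{-\sigma,i}\,\partial_iZ_{\sigma,2}\big),\\
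V_\sigma=\Big(Z_{-\sigma,1}-c_{-\sigma},\ \frac{Z_{-\sigma,2}-Z_{-\sigma,1}\,\eta_x-e^{-|z||D|}g}{1+\eta_z}\Big).
\end{gather*}
The second component of $V_\sigma$ vanishes at $z=0$.

\begin{proposition}\label{P:red}
Let $m\ge4$. Through \eqref{Z}, the sheets of class $m$ with $\|f\|_{H^{7/2}}<\rho$ correspond exactly to the real solutions in $C(X^m)\cap C^1(X^{m-1})$, with the same bound, of
\begin{equation}\label{sys}
\begin{cases}
f_t=g,\\
g_t+\Pi\big(2\bar u\,g_x+(\bar u^2-a)f_{xx}\big)=\Pi F,\\
\partial_t\omega_\sigma+c_{-\sigma}\partial_x\omega_\sigma+V_\sigma\cdot\bar\nabla\omega_\sigma=Q_\sigma\qquad(\text{in the variables }(x,z)).
\end{cases}
\end{equation}
Moreover $\bar u$, $a$, $F$, $V_\sigma$ and $Q_\sigma$ are tame on the ball of radius $\rho$ in $X^3$. The first three take values in $H^{m-1/2}$, and the last two in $\cH^m$ and $\cH^{m-1}$ respectively.
\end{proposition}

\begin{proof}
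The divergence constraints and the first two conditions in \eqref{bc} are equivalent to \eqref{Z} with $g=f_t$. Assume them, and put $\mathbf A_\sigma=\partial_tZ_\sigma+Z_{-\sigma}\cdot\nabla Z_\sigma\in\cH^3$, in the physical variables. The remaining equations say that $\mathbf A_1=\mathbf A_{-1}=-\nabla q$, with $q^+=q^-$ on $\Gamma$.

We have $\dv\mathbf A_\sigma=\varrho$. The condition $\curl\mathbf A_\sigma=0$ is the third equation of \eqref{sys}. Let $k_\sigma$ be the trace of $Z_{\sigma,1}$, and put $D_\sigma=\partial_t+k_\sigma\partial_x$. The trace of $Z_{\sigma,2}$ is $D_\sigma f$, and the trace of $\mathbf A_\sigma$ is $D_{-\sigma}(k_\sigma,D_\sigma f)$. Hence
\[
\mathbf A^\pm_\sigma\cdot N=D_{-\sigma}D_\sigma f-f_xD_{-\sigma}k_\sigma=g_t+\ell^\pm ,
\]
which does not depend on $\sigma$.

Suppose that the third equation of \eqref{sys} holds. Then $\mathbf A_1-\mathbf A_{-1}$ is harmonic with zero normal trace, so $\mathbf A_1=\mathbf A_{-1}=:\mathbf A$. This field is irrotational and decays, so it is the gradient of a periodic function $-q$. We can normalize $q^\pm$ so that $q^+=q^-$ on $\Gamma$ if and only if $\mathbf A\cdot\mathbf t$ has no jump. The fields $P^\pm=\mathbf A^\pm-\nabla\pi^\pm$ are harmonic. They have the same tangential traces as $\mathbf A^\pm$, and normal traces $n^\pm=g_t+\ell^\pm-r^\pm$. By Lemma \ref{L:jump}, there is no jump exactly when
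\[
\tfrac12\big(n^++n^--\cK_f(n^+-n^-)\big)=g_t+2\bar u\,g_x+(\bar u^2-a)f_{xx}-F
\]
vanishes. The left-hand side has zero mean, so this is the second equation of \eqref{sys}.

By Lemma \ref{L:dir} and Moser's inequalities, $Z_\sigma-c_\sigma e_1$, $V_\sigma$ and $\nabla\pi$ are tame with values in $\cH^m$, and $Q_\sigma$ with values in $\cH^{m-1}$. So $\bar u$, $a$ and $r^\pm$ are tame with values in $H^{m-1/2}$. The terms $\ell^\pm$ have one derivative less, but they are bounded in $H^{3/2}$ on the ball. This is all that Lemma \ref{L:K} requires.
\end{proof}

\subsection{The leading terms}
For a function $\vphi$ with $\phi=\HH[\vphi]$, put
\[
F_0(\vphi)=\tfrac12|D|(\vphi_x^2+\phi_x^2)+\phi_x\vphi_{xx}-\vphi_x\phi_{xx}-\big([\vphi;\HH]\vphi_{xx}\big)_x .
\]

\begin{lemma}\label{L:taylor}
The maps $\bar u$ and $V_\sigma$ vanish at the origin, and $F$ and $Q_\sigma$ vanish there to second order. When $g=0$ and $\omega=0$,
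\[
Q_\sigma=0,\qquad a=\eps\mu-2|D|f+O(f^2),\qquad F=F_0(f)+O(f^3).
\]
Equation \eqref{HT} is the same as
\begin{equation}\label{HT2}
\vphi_{\tau\tau}-(\mu-2|D|\vphi)\vphi_{xx}=F_0(\vphi).
\end{equation}
\end{lemma}

\begin{proof}
The first statement is clear from the definitions. If $g=0$ and $\omega=0$, then $Z_\sigma=c_\sigma(e_1+Y)$, with a harmonic field $Y$ that does not depend on $\sigma$. Consequently $Q_\sigma=-c_1c_{-1}\dv Y\curl Y=0$.

To first order $Y=(-\eta_z,\eta_x)$, whose traces are $(\pm|D|f,f_x)$. Put $s^\pm=U^2-(B^\pm)^2$. By \eqref{state}, $s^+-s^-=2$ and $s^++s^-=-2\eps\mu$. Therefore
\[
\bar u^2-a=\tfrac12\sum_\pm s^\pm(1+Y_1^\pm)^2=-\eps\mu+2|D|f+O(f^2),\qquad\ell^+-\ell^-=2f_{xx}+O(f^2).
\]
By Lemma \ref{L:K}, the second term of \eqref{F} has quadratic part $-([f;\HH]f_{xx})_x$. Next, $\varrho^\pm=s^\pm|\nabla Y|^2=\frac12s^\pm\Delta|Y|^2$. So $\pi^\pm$ is $\frac12s^\pm$ times the difference between $|Y|^2$ and the harmonic extension of its trace. To second order,
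\[
r^\pm=\tfrac12s^\pm(\partial_z\pm|D|)|\bar\nabla\eta|^2\big|_{z=0^\pm}
=\pm s^\pm\Big(\tfrac12|D|\big(f_x^2+(|D|f)^2\big)+f_{xx}|D|f-f_x|D|f_x\Big).
\]
This gives the expansion of $F$. Finally,
\[
F_0(\vphi)-2\phi_x\vphi_{xx}=\Big(\tfrac12\HH[\vphi_x^2+\phi_x^2]-\vphi_x\phi_x+\HH[\vphi\vphi_{xx}]-\vphi\phi_{xx}\Big)_x .
\]
By \eqref{cotlar}, the first two terms in the bracket add up to $\HH[\phi_x^2]$, and the last two to $\HH[\phi\phi_{xx}]+\phi\vphi_{xx}$. Their sum is $\frac12\HH[\phi^2]_{xx}+\phi\vphi_{xx}$.
\end{proof}

\subsection{The rescaled system}
Put $h=\sqrt\eps$. Evaluating at $(f,g,\omega)=(h^2\vphi,h^3\psi,h^3\xi)$, we define
\[
v=h^{-1}\bar u,\quad\fa=h^{-2}a,\quad\mathcal F=h^{-4}\Pi F,\quad\cV=h^{-1}V,\quad\mathcal Q=h^{-4}Q .
\]
In the time $\tau=ht$, system \eqref{sys} becomes
\begin{equation}\label{S}
\cP(W):=\cL(W)W-\cG(W)=0,
\end{equation}
where $\cG=(0,\mathcal F,\mathcal Q)$ and, omitting the indices of $\dot\xi$,
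\[
\cL(W)\dot W=\Big(\dot\vphi_\tau-\dot\psi,\ \ \dot\psi_\tau+\Pi\big(2v\dot\psi_x+(v^2-\fa)\dot\vphi_{xx}\big),\ \ \dot\xi_\tau+h^{-1}c\,\dot\xi_x+\cV\cdot\bar\nabla\dot\xi\Big).
\]
From now on $M\ge1$ is given and $h\le h_0(M)$ is small. Constants may depend on $M$, but not on $h$ unless stated.

\begin{proposition}\label{P:scal}
Let $\mathsf R$ be one of the maps $v$, $\fa-\mu+2|D|\vphi$, $\mathcal F-\Pi F_0(\vphi)$, $\cV$, $\mathcal Q$, and let $Y^m$ be its target space from Proposition \ref{P:red}. Then $\mathsf R(0)=0$ and, for $\|W\|_3\le M$,
\begin{equation}\label{rem}
\|d\mathsf R(W)\dot W\|_{Y^m}\le C_mh\big(\|\dot W\|_m+\|W\|_m\|\dot W\|_3\big).
\end{equation}
The map $F_0$ satisfies \eqref{rem} without the factor $h$. If $\|W\|_4\le1$, then $\|\cG(W)\|_4\le C\|W\|_4^2$.
\end{proposition}

\begin{proof}
Freeze the planar state. Evaluate the maps of Proposition \ref{P:red} at $(\zeta^2\vphi,\zeta^3\psi,\zeta^3\xi)$, for complex $W$ with $\|W\|_3<M+1$. They are holomorphic in a disc $|\zeta|<2h_0(M)$, and bounded there by $C_m(1+\|W\|_m)$. By Lemma \ref{L:taylor}, their expansions in $\zeta$ are
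\begin{gather*}
\bar u=O(\zeta^2),\qquad V=O(\zeta^2),\qquad Q=O(\zeta^5),\\
a=\eps\mu-2\zeta^2|D|\vphi+O(\zeta^3),\qquad F=\zeta^4F_0(\vphi)+O(\zeta^5).
\end{gather*}
Cauchy's estimates bound the coefficients, and the constants in the remainders, by $C_m(1+\|W\|_m)$. Put $\zeta=h$ and apply Lemma \ref{L:cauchy}. The last statement is the Schwarz lemma, since $\cG$ vanishes to second order.
\end{proof}

The following quantity plays the role of the time derivative of $\fa$:
\[
\fb:=\fa_\tau+v\fa_x-v_x\fa .
\]
Let $W$ solve \eqref{S} with $\|W\|_4\le M$. The equation gives $\|W_\tau\|_3\le C(\|W\|_4+h^{-1}\|\xi\|_{\cH^3})$. The factor $h$ in \eqref{rem} compensates the factor $h^{-1}$, and we obtain
\begin{equation}\label{b}
\|v_\tau\|_{L^\infty}+\|\fa_\tau+2|D|\psi\|_{L^\infty}+\|\fb+2|D|\psi\|_{L^\infty}\le C\big(h\|W\|_4+\|\xi\|_{\cH^3}\big).
\end{equation}

\section{The linearized equation}\label{s:lin}

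\subsection{The energy identity}
Let $m\ge3$, and let $W\in C(X^m)\cap C^1(X^3)$ be real with $\|W\|_3\le M$. Put
\[
\beta=\|W\|_3+\|v_\tau\|_{L^\infty}+\|\fa_\tau\|_{L^\infty}.
\]
Let $\dot W\in C(X^{m+1})\cap C^1(X^m)$ solve $\cL(W)\dot W=G$, with $G=(0,G_1,G_2)$. For $s=m-\frac12$ and a parameter $\Lambda\ge0$, set
\begin{gather*}
w=|D|^s\dot\vphi,\qquad p=w_\tau+vw_x-\Lambda w,\\
J^2=\|p\|^2+\Lambda^2\|w\|^2+\|\dot\xi\|^2_{\cH^{m-1}},\qquad\cE=J^2+\int_\T\fa\,w_x^2\,dx .
\end{gather*}
We do not assume $\fa\ge0$, so $\cE$ may be negative. With constants independent of $\Lambda$,
\begin{equation}\label{norms}
\|\dot W\|_m\le C(J+\|w_x\|)\le C'(1+\Lambda)\|\dot W\|_m .
\end{equation}
For $\Lambda=1$ we can estimate $w_\tau=p+w-(vw)_x+v_xw$ in $H^{-1}$, which gives
\begin{equation}\label{low}
\|\dot W\|_{m-1}\le CJ .
\end{equation}

\begin{lemma}\label{L:id}
We have
\[
\cE'=2\Lambda\cE-4\Lambda\|p\|^2-2\Lambda\|\dot\xi\|^2_{\cH^{m-1}}+\int_\T\fb\,w_x^2\,dx+\mathcal R,
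\]
where, with $C$ independent of $\Lambda$ and $h$,
\[
|\mathcal R|\le CJ\big(\beta J+\beta\|\dot W\|_m+\|W\|_m\|\dot W\|_3+\|G\|_m\big).
\]
\end{lemma}

\begin{proof}
Apply $|D|^s$ to the second equation. Since $|D|^s\Pi=|D|^s$,
\[
w_{\tau\tau}+2vw_{\tau x}+(v^2-\fa)w_{xx}=R:=|D|^sG_1-[|D|^s;2v]\dot\psi_x-[|D|^s;v^2-\fa+\mu]\dot\vphi_{xx}.
\]
By \eqref{c1} and Proposition \ref{P:scal}, $\|R\|\le C(\beta\|\dot W\|_m+\|W\|_m\|\dot W\|_3+\|G\|_m)$. With $\mathcal D=\partial_\tau+v\partial_x$,
\begin{gather*}
\mathcal Dw=p+\Lambda w,\qquad\mathcal Dw_x=p_x+\Lambda w_x-v_xw_x,\\
\mathcal Dp=\fa w_{xx}+(\mathcal Dv)w_x+R-\Lambda p-\Lambda^2w .
\end{gather*}
Put $e=p^2+\Lambda^2w^2+\fa w_x^2$, and use $\frac d{d\tau}\int e=\int(\mathcal De+v_xe)$. The terms $\pm2\Lambda^2pw$ cancel, and $2\fa(pw_x)_x$ is integrated by parts. We find
\begin{multline}\label{id}
\frac d{d\tau}\int e=2\Lambda\int e-4\Lambda\|p\|^2+\int\fb\,w_x^2\\
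+\int v_x(p^2+\Lambda^2w^2)+2\int p\,\big((\mathcal Dv-\fa_x)w_x+R\big).
\end{multline}
The second line obeys the bound claimed for $\mathcal R$.

In the equation for $\dot\xi$, the operator $h^{-1}c\,\partial_x$ is skew-adjoint in $\cH^{m-1}$. The field $\cV$ is tangent to $\{z=0\}$, and its $W^{1,\infty}$ norm is at most $C\beta$. By \eqref{c2} and integration by parts, $\frac d{d\tau}\|\dot\xi\|^2_{\cH^{m-1}}$ obeys the same bound.
\end{proof}

Since $|\fb|\le C\beta$, the case $\Lambda=0$ gives
\begin{equation}\label{E0}
|\cE'|\le C\|\dot W\|_m\big(\beta\|\dot W\|_m+\|W\|_m\|\dot W\|_3+\|G\|_m\big).
\end{equation}
If $\fa$ has a positive lower bound, then $\cE$ is equivalent to $\|\dot W\|_m^2$ and \eqref{E0} is a standard energy inequality.

\subsection{A one-sided estimate across the transition}
Let $W$ solve \eqref{S}, with $\|W\|_4\le M$. By \eqref{b}, $\beta\le C\|W\|_4$. Let $W'=(\vphi',\vphi'_\tau,\xi')$ be a second state, with $\|W'\|_3\le M$ and $\|W'\|_{m+1}\le M'$. Assume that both lie in $C(X^{m+1})\cap C^1(X^m)$. The difference $\dot W=W-W'$ solves
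\[
\cL(W)\dot W=G:=\cG(W)-\cG(W')-\big(\cL(W)-\cL(W')\big)W'-\cP(W').
\]
The singular term $h^{-1}c\,\partial_x$ cancels in $\cL(W)-\cL(W')$. Since $\|W\|_m\|\dot W\|_3\le(M'+2M)\|\dot W\|_m$, Proposition \ref{P:scal} gives
\begin{equation}\label{G}
\|G\|_m+\|W\|_m\|\dot W\|_3\le C(m,M,M')\|\dot W\|_m+\|\cP(W')\|_m .
\end{equation}

\begin{proposition}\label{P:one}
In this setting, assume that the coefficients of $W$ satisfy
\begin{equation}\label{ol}
\fb\le K\fa-\gamma
\end{equation}
for some $K,\gamma>0$. There are $K_1,c>0$, depending only on $m,M,M',K,\gamma$, such that for all $\Lambda\ge0$, and at all times when $\fa\ge-\gamma/(4K_1)$,
\begin{equation}\label{one}
\cE'+c\|\dot W\|_m^2\le(2\Lambda+K_1)\cE+\|\cP(W')\|_m^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{L:id}, \eqref{G}, \eqref{norms} and Young's inequality,
\[
|\mathcal R|\le\tfrac\gamma4\|w_x\|^2+C_0J^2+\|\cP(W')\|_m^2 .
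\]
Take $K_1=K+C_0+\gamma$. If $\fa\ge-\gamma/(4K_1)$, then \eqref{ol} implies $\fb\le K_1\fa-\frac34\gamma$. Hence
\[
\cE'\le(2\Lambda+K_1)\cE-\tfrac\gamma2\big(J^2+\|w_x\|^2\big)+\|\cP(W')\|_m^2,
\]
and \eqref{norms} concludes the proof.
\end{proof}

\subsection{Local existence}

\begin{proposition}\label{P:loc}
Let $W_\ini\in X^\infty$ satisfy $\|W_\ini\|_4\le M-1$ and $\fa(W_\ini)\ge c_0>0$. Then \eqref{S} has a smooth solution with this datum on $[-T_0,T_0]$, where $T_0=T_0(h,M,c_0)>0$. As long as $\fa>0$, it is unique in $C(X^4)\cap C^1(X^3)$.
\end{proposition}

\begin{proof}
Here constants may depend on $h$. Start from $W_0=W_\ini$ and solve
\[
\cL(W_n)W_{n+1}=\cG(W_n),\qquad W_{n+1}(0)=W_\ini .
\]
This linear problem has smooth coefficients. It consists of transport equations tangent to the boundary, and of a wave equation that is strictly hyperbolic when $\fa(W_n)>0$. The projection $\Pi$ is handled by solving without it and subtracting the mean.

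Suppose that $\|W_n\|_4\le R_1$ and $\|\partial_\tau W_n\|_3\le R_2$ on $[-T_0,T_0]$. For small $T_0$ we then have $\|W_n\|_3\le M$ and $\fa(W_n)\ge c_0/2$. Estimate \eqref{E0} gives $\|W_{n+1}\|_4^2\le C(M,c_0)+C(R_1,R_2)T_0$, and the equation then bounds $\|\partial_\tau W_{n+1}\|_3$ in terms of $R_1$. So the hypothesis propagates if we choose $R_1$, then $R_2$, then $T_0$.

For $m>4$, \eqref{E0} gives $|\cE'|\le C_m(\|W_{n+1}\|_m^2+\|W_n\|_m^2)$. Thus the sequence is bounded in every $C(X^m)$, on the same interval. Finally, $\cL(W_n)(W_{n+1}-W_n)$ is bounded in $X^3$ by $C\|W_n-W_{n-1}\|_3$. So \eqref{E0} gives a contraction in $C(X^3)$ for small $T_0$. By interpolation, the sequence converges to a smooth solution. Uniqueness follows from \eqref{E0} and \eqref{G} with $m=3$.
\end{proof}

The same proof applies to \eqref{HT2}, for which $v=0$ and $\xi$ is absent; see also \cite{MST1,MST2}.

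\section{The nonlinear problem}\label{s:nl}

\subsection{Proof of Theorem \ref{T1} and of Theorem \ref{T2}(1)}\label{ss:conv}
Extend $\vphi^0$ to a smooth function on $[0,T+1]\times\T$ with zero mean. The extension need not solve \eqref{HT}. Put
\[
W^0(\tau)=\big(\vphi^0,\ \vphi^0_\tau,\ \xi^0(x-c\tau/h,z)\big),\qquad M=3+\sup_\tau\|W^0\|_4,
\]
where $\xi^0=0$ in Theorem \ref{T2}. The norms of $W^0(\tau)$ do not depend on $h$. By \eqref{HT2} and Proposition \ref{P:scal},
\begin{equation}\label{res}
\|\cP(W^0)\|_m\le C_m\big(h+(\tau-T)_+\big).
\end{equation}

\emph{Step 1: the one-sided condition.} We claim that there are $K,\gamma>0$, $\delta_1\in(0,1)$ and $T_1\ge T$ such that, for small $h$, any solution of \eqref{S} satisfies
\begin{equation}\label{ol2}
\fb\le K\fa-2\gamma
\end{equation}
at all times $\tau\le T_1$ when $\|W-W^0\|_4\le\delta_1$. At such times
\begin{equation}\label{aa}
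|\fa-\fa^0|\le C\big(h+\|W-W^0\|_4\big).
\end{equation}

In Theorem \ref{T1}, take $T_1=T$. For small $\delta_1$ and $h$, the function $\fa$ has a positive lower bound. By \eqref{b}, $\fb$ is bounded, so a large $K$ works.

In Theorem \ref{T2}, \eqref{trans} and compactness give $K,\gamma$ such that $\fa^0_\tau\le K\fa^0-4\gamma$ on $[0,T]$. Hence $\fa^0_\tau\le K\fa^0-3\gamma$ on $[0,T_1]$, where $T_1=T+\vartheta$ and $\vartheta>0$ is small. Since $\xi^0=0$, \eqref{b} gives $|\fb-\fa^0_\tau|\le C(h+\delta_1)$. With \eqref{aa}, this proves the claim.

\emph{Step 2: the error estimate.} For small $\delta_0$ and $h$, we have $\fa(W_\ini)>0$. Let $\tau_*\in(0,T_1]$ be the supremum of the times up to which a smooth solution exists with $\fa>0$ and $\|W-W^0\|_4\le\delta_1$. On $[0,\tau_*)$, apply Proposition \ref{P:one} with $W'=W^0$ and $\Lambda=1$. Gronwall's lemma, \eqref{res} and \eqref{low} give, for all $m\ge5$,
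\begin{equation}\label{conv}
\|W-W^0\|_{m-1}\le C_m\Big(\|W_\ini-W^0_\ini\|_m+h+(\tau-T)_+^{3/2}\Big).
\end{equation}
No positive lower bound for $\fa$ enters here.

Thus $W$ is bounded in every $X^m$. By the equation, it extends to a smooth solution on $[0,\tau_*]$. Taking $m=5$ and decreasing $\vartheta$, $\delta_0$ and $h$, we get $\|W-W^0\|_4\le\delta_1/2$. By Proposition \ref{P:loc}, either $\tau_*=T_1$ or $\min\fa(\tau_*,\cdot)=0$. In Theorem \ref{T1} the second case cannot occur, and \eqref{conv} contains \eqref{err}. That theorem is proved.

\emph{Step 3: the transition time.} In Theorem \ref{T2}, put $e_0=h+\|W_\ini-W^0_\ini\|_5$. Integrating $\fa^0_\tau\le K\fa^0-3\gamma$ from time $T$, we obtain $c>0$ such that
\[
\min\fa^0(\tau,\cdot)\ge c(T-\tau)\quad(\tau\le T),\qquad\min\fa^0(\tau,\cdot)\le-c(\tau-T)\quad(T\le\tau\le T_1).
\]
Suppose that $\tau_*>T$. Then \eqref{aa} and \eqref{conv} give
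\[
0\le\min\fa(\tau_*,\cdot)\le-c(\tau_*-T)+Ce_0+C(\tau_*-T)^{3/2}.
\]
Fix $\vartheta$ so small that the last term can be absorbed. Then $\tau_*-T\le Ce_0$, which is less than $\vartheta$ for small $\delta_0$ and $h$. So $\tau_*<T_1$ in every case, and $\min\fa(\tau_*,\cdot)=0$. If $\tau_*\le T$, this equality gives $c(T-\tau_*)\le Ce_0$. Theorem \ref{T2}(1) follows, with $T_\eps=\tau_*/h$. \qed

\subsection{Proof of Theorem \ref{T2}(2)}
Fix $\eps$. For each datum in $\mathcal O$, the solution satisfies $\|W\|_4\le M-2$ and \eqref{ol2} on $[0,\tau_*]$. For rational $T'>0$, let $\mathcal S_{T'}$ be the set of data in $\mathcal O$ such that $\tau_*<T'$ and \eqref{S} has a solution in $C([0,T'];X^4)\cap C^1([0,T'];X^3)$ with $\|W\|_4\le M$. By continuity in time and Proposition \ref{P:red}, any datum with a continuation of class $4$ lies in some $\mathcal S_{T'}$. By Baire's theorem, it suffices to prove that each $\mathcal S_{T'}$ is nowhere dense.

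Suppose that $\mathcal S_{T'}$ is dense in a nonempty open set $\mathcal O'\subset\mathcal O$. Fix a datum in $\mathcal S_{T'}\cap\mathcal O'$, with solution $W$ on $[0,T']$ and transition time $\tau_*$. There is $k\ge4$ such that $\mathcal O'$ contains all smooth data close enough to $W(0)$ in $X^k$. Below, constants may depend on $W$ and $k$, but not on the large parameter $\lambda$.

Let $K_1$ be given by Proposition \ref{P:one} for $m=3$ and $M'=M$. The functions $\fa$ and $\fb$ are continuous. So there is $\tau_2\in(\tau_*,T')$ such that \eqref{ol} and $\fa\ge-\gamma/(4K_1)$ hold on $[0,\tau_2]$. Integrating \eqref{ol2} along the curves $dx/d\tau=v$, we also get
\begin{equation}\label{lin}
\fa(\tau,x)\ge c(\tau_*-\tau)\qquad(0\le\tau\le\tau_*).
\end{equation}

\emph{Step 1: a concentrated perturbation.} Let $x_*$ be a zero of $\fa(\tau_*,\cdot)$, and put $\tau_1=\tau_*-\lambda^{-2}$. Since $\fa$ is smooth and nonnegative up to time $\tau_*$,
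\[
\fa(\tau_1,x)\le C\big(\lambda^{-2}+|x-x_*|^2\big),
\]
where $|x-x_*|$ is the distance on $\T$. Choose a nonzero real even function $\chi\in C^\infty(\R)$ supported in $[-2,-1]\cup[1,2]$, and set
\[
w_\lambda=\kappa_\lambda\sum_{n\in\mathbb Z}\chi(n/\lambda)e^{in(x-x_*)},
\]
with $\kappa_\lambda\sim\lambda^{-1/2}$ chosen so that $\|w_\lambda\|=1$. The Fourier coefficients of $(e^{i(x-x_*)}-1)\partial_xw_\lambda$ are $O(\lambda^{-1/2})$, and only $O(\lambda)$ of them are nonzero. Hence $\||x-x_*|\,\partial_xw_\lambda\|\le C$. With $v_*=v(\tau_1,x_*)$, it follows that
\begin{equation}\label{packet}
\int_\T\fa(\tau_1,x)(\partial_xw_\lambda)^2dx+\big\|(v(\tau_1,\cdot)-v_*)\partial_xw_\lambda\big\|^2\le C .
\end{equation}
Define
\[
Y_\lambda=|D|^{-5/2}\big(w_\lambda,\ -v_*\partial_xw_\lambda,\ 0\big),
\]
so that $\|Y_\lambda\|_k\le C\lambda^{k-2}$.

\emph{Step 2: solving backward.} Let $\tilde W$ be the solution with $\tilde W(\tau_1)=W(\tau_1)-\delta Y_\lambda$, where $\delta$ is a negative power of $\lambda$ to be chosen. We follow it backward in time as long as $\|\tilde W-W\|_k\le\lambda^{-3}$. By \eqref{lin}, $\fa(\tilde W)\ge\frac c2(\tau_*-\tau)$ there, for large $\lambda$.

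Apply \eqref{E0} and \eqref{G} with $m=k$, with the coefficients of $\tilde W$, and with the smooth solution $W$ as the second state. By \eqref{norms},
\[
|\cE'|\le C\|\tilde W-W\|_k^2\le\frac{C_1}{\tau_*-\tau}\,\cE .
\]
Therefore $\cE(\tau)\le C\lambda^{2C_1}\cE(\tau_1)$ for $\tau\le\tau_1$, and
\[
\|\tilde W-W\|_k\le C\lambda^{C_1+k-1}\delta .
\]
Choose $\delta=\lambda^{-C_1-k-3}$. The right-hand side is then $C\lambda^{-4}$. By Proposition \ref{P:loc}, for large $\lambda$ the solution $\tilde W$ exists on $[0,\tau_1]$, and $\tilde W(0)\in\mathcal O'$.

We can now approximate $\tilde W(0)$ by data in $\mathcal S_{T'}$. Since $\fa(\tilde W)>0$ on $[0,\tau_1]$, estimates \eqref{E0} and \eqref{G} with $m=3$ show that the corresponding solutions converge to $\tilde W$ in $C([0,\tau_1];X^3)$. So there is a solution $W'$ on $[0,T']$, with $\|W'\|_4\le M$, such that $\dot W=W-W'$ satisfies
\begin{equation}\label{start}
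\|\dot W(\tau_1)-\delta Y_\lambda\|_3\le\delta/\lambda .
\end{equation}

\emph{Step 3: the contradiction.} Apply Proposition \ref{P:one} to $\dot W$ on $[\tau_1,\tau_2]$, with $m=3$, $\cP(W')=0$ and $\Lambda=\lambda^{1/4}$. By \eqref{packet} and \eqref{start}, $\cE(\tau_1)\le C\Lambda^2\delta^2$. At the other end, $\cE(\tau_2)\ge\int\fa w_x^2\ge-C$, because both solutions are bounded. Integrating \eqref{one}, we get
\[
c\int_{\tau_1}^{\tau_2}e^{-(2\Lambda+K_1)(\tau-\tau_1)}\|\dot W\|_3^2\,d\tau\le C\Lambda^2\delta^2+Ce^{-2\Lambda(\tau_2-\tau_*)} .
\]
The last term is negligible, since $\delta$ is a power of $\lambda$. Thus, for large $\lambda$,
\begin{equation}\label{int}
\int_{\tau_1}^{\tau_1+1/\Lambda}\|\dot W\|_3^2\,d\tau\le C_2\Lambda^2\delta^2 .
\end{equation}
We have $\|w_\tau\|\le C\|\dot W\|_3$. So \eqref{start}, \eqref{int} and the Cauchy--Schwarz inequality give a constant $c_1>0$ such that
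\[
\|w(\tau)-\delta w_\lambda\|\le\delta/2\qquad\text{for }\tau_1\le\tau\le\tau_1+c_1\Lambda^{-2}.
\]
All frequencies of $w_\lambda$ are at least $\lambda$ in modulus, so $\|w_x\|\ge\lambda\delta/2$ on this interval. Inserting this in \eqref{int} yields $\Lambda^{-2}\lambda^2\le C\Lambda^2$, that is, $\lambda^2\le C\lambda$. This is false for large $\lambda$. \qed

\subsection{Proof of Theorem \ref{T3}}
(1) Take $M=2$. While $\|W\|_4$ is less than a small constant, we have $\fa\ge\mu/2$. Use \eqref{E0} with $m=4$, $\dot W=W$ and $G=\cG(W)$. By \eqref{b} and Proposition \ref{P:scal},
\[
|\cE'|\le C\|W\|_4^3\le C'\cE^{3/2}.
\]
Hence $\|W\|_4\le C\delta$ for $\tau\le c/\delta$. Proposition \ref{P:loc} continues the smooth solution to that time.

(2) Put $S=\mu/(2\max|D|\psi^0)$ and $\fa^1(\varsigma,x)=\mu-2\varsigma|D|\psi^0$. This function satisfies \eqref{trans} in the variable $\varsigma$, at time $S$. As in Subsection \ref{ss:conv}, there are $K,\gamma,\vartheta>0$ such that $\fa^1_\varsigma\le K\fa^1-2\gamma$ for $\varsigma\le S+\vartheta$.

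Let $A\ge1$, and let $\vphi^0$ solve \eqref{HT2} with data $(0,A\psi^0)$. Consider the maximal interval $[0,T)$ on which it is smooth, $A\tau\le S+\vartheta$, $\fa^0>0$, and
\begin{equation}\label{boot}
\|\vphi^0-A\tau\psi^0\|_{H^{7/2}}+\|A^{-1}\vphi^0_\tau-\psi^0\|_{H^{5/2}}\le\delta_1 .
\end{equation}
For a small $\delta_1$ independent of $A$, we have on this interval
\begin{equation}\label{olA}
\fa^0_\tau\le A(K\fa^0-\gamma).
\end{equation}
Let $s=m-\frac12$ with $m\ge3$, and put $w=|D|^s\vphi^0$ and $E=\|w_\tau\|^2+\int\fa^0w_x^2$. Use \eqref{id} with $v=0$ and $\Lambda=0$. Here $R=|D|^sF_0(\vphi^0)+[|D|^s;\fa^0-\mu]\vphi^0_{xx}$, and $\|R\|\le C_s\|w_x\|$ because $\vphi^0$ is bounded in $H^{7/2}$. By \eqref{olA},
\[
E'\le AK\int\fa^0w_x^2-A\gamma\|w_x\|^2+C_s\|w_\tau\|\|w_x\|\le(AK+C_s')E .
\]
Since $E(0)\le C_sA^2$ and $A\tau$ is bounded, we obtain $\|\vphi^0_\tau\|_{H^s}\le C_sA$, and then $\|\vphi^0\|_{H^s}\le C_s$, for all $s$. Equation \eqref{HT2} now gives $\|\vphi^0_{\tau\tau}\|_{H^s}\le C_s$.

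So $\vphi^0$ is smooth on $[0,T]$, and the left-hand side of \eqref{boot} is $O(A^{-2})$. In particular $\fa^0(\tau,\cdot)=\fa^1(A\tau,\cdot)+O(A^{-2})$. The function $\fa^1(S+\vartheta,\cdot)$ takes negative values. For large $A$, the interval must therefore end because $\min\fa^0(T,\cdot)=0$, and $AT=S+O(A^{-2})$. By \eqref{olA}, the loss of hyperbolicity is transversal. \qed

\appendix
\section{Some elliptic estimates}\label{s:app}

\begin{proof}[Proof of Lemma \ref{L:dir}]
For $f=0$ and $k\ge0$, the map $\Psi\mapsto(\Delta\Psi,\Psi|_{z=0})$ is an isomorphism from $\mathbb C+\cH^{k+2}$ onto $\cH^k\times H^{k+3/2}$. Indeed, the mean of $\Psi$ in $x$ is found by integrating twice from infinity and adjusting the constant. For the remaining part, we lift the boundary value and use the Lax--Milgram lemma and elliptic regularity. Coercivity holds because, for real $\Psi$ with zero mean in $x$ and $\tilde\Psi=e^{|z|/2}\Psi$,
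\[
\int\bar\nabla\Psi\cdot\bar\nabla(e^{|z|}\Psi)=\int\big(|\bar\nabla\tilde\Psi|^2-\tfrac14\tilde\Psi^2\big)\ge\tfrac34\int|\bar\nabla\tilde\Psi|^2 .
\]

In general, the Laplacian in the variables $(x,z)$ is
\[
\partial_x^2+\partial_z^2+\alpha_1\partial_x\partial_z+\alpha_2\partial_z^2+\alpha_3\partial_z .
\]
The coefficients are holomorphic in $f$, and
\[
\|\alpha_1\|_{\cH^m}+\|\alpha_2\|_{\cH^m}+\|\alpha_3\|_{\cH^{m-1}}\le C_m\|f\|_{H^{m+1/2}} .
\]
For small $\rho$, a Neumann series solves the problem for $k=0,1,2$. This proves the case $m=3$.

For $m>3$, apply the estimate for $k=0$ to $\partial_x^{m-1}\Psi$, using difference quotients. Then recover the remaining derivatives one at a time, by solving the equation for $\Psi_{zz}$. By \eqref{c2} and the product inequality,
\[
\|\bar\nabla\Psi\|_{\cH^m}\le C_m\big(d_m+\|\bar\nabla\Psi\|_{\cH^{m-1}}+\|f\|_{H^{m+1/2}}\|\bar\nabla\Psi\|_{L^\infty}\big).
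\]
No further smallness is needed, and the estimate follows by induction. The solution operator is the inverse of a holomorphic family of isomorphisms, so it is holomorphic.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:K}]
Let $r=m+\frac12$. For a kernel $k(x,x')=\sum\hat k(l,l')e^{ilx+il'x'}$, define
\[
|k|_{\mathcal A}=\sum_{l,l'}|\hat k(l,l')|,\qquad|k|_r=\sup_{l'}\Big(\sum_l(1+|l|)^{2r}|\hat k(l,l')|^2\Big)^{1/2}.
\]
The inequalities of Minkowski and Young give
\begin{gather}
\Big\|\int_\T k(\cdot,x')n(x')\,dx'\Big\|_{H^r}\le C|k|_r\|n\|_{H^1},\label{k1}\\
|k_1\cdots k_j|_r\le j^r\sum_i|k_i|_r\prod_{i'\ne i}|k_{i'}|_{\mathcal A}.\label{k2}
\end{gather}
Take $k_1=f(x)-f(x')$ and $k_2=k_1\cot\frac{x-x'}2$. For $j>0$,
\[
(e^{ijx}-e^{ijx'})\cot\frac{x-x'}2=i(e^{ix}+e^{ix'})\sum_{l=0}^{j-1}e^{ilx+i(j-1-l)x'},
\]
and the case $j<0$ follows by conjugation. So, for $i=1,2$, the coefficient $\hat k_i(l,l')$ vanishes unless $ll'\ge0$, and $|\hat k_i(l,l')|\le2|\hat f(l+l')|$. Hence
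\[
|k_i|_r\le C\|f\|_{H^r},\qquad|k_i|_{\mathcal A}\le C\|f\|_{H^2}.
\]
Now $\Theta_f=\arctan\big(k_2\tanh(k_1/2)/k_1\big)$ is a convergent power series in $(k_1,k_2)$, with lowest term $k_2/2$. By \eqref{k2}, its part of degree $j$ has norm $|\cdot|_r$ at most $C^jj^{r+1}\|f\|_{H^2}^{j-1}\|f\|_{H^r}$. The series therefore converges for $\|f\|_{H^2}<\rho$, with $\rho$ independent of $r$. By \eqref{k1}, this proves the bound and the holomorphy. Finally, $\frac12\int k_2\,n\,dx'=\pi[f;\HH]n$, which identifies the part of degree one.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} G.~Al\`\i, J.~K.~Hunter, \emph{Nonlinear surface waves on a tangential discontinuity in magnetohydrodynamics}, Quart. Appl. Math. 61 (2003).

\bibitem{Ax} W.~I.~Axford, \emph{Note on a problem of magnetohydrodynamic stability}, Canad. J. Phys. 40 (1962).

\bibitem{CL} Y.~Cai, Z.~Lei, \emph{Global current-vortex sheets in the two-dimensional ideal incompressible MHD}, arXiv:2410.20782.

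\bibitem{CMST} J.-F.~Coulombel, A.~Morando, P.~Secchi, P.~Trebeschi, \emph{A priori estimates for 3D incompressible current-vortex sheets}, Comm. Math. Phys. 311 (2012).

\bibitem{HT} J.~K.~Hunter, J.~B.~Thoo, \emph{On the weakly nonlinear Kelvin--Helmholtz instability of tangential discontinuities in MHD}, J. Hyperbolic Differ. Equ. 8 (2011).

\bibitem{LMX} N.~Lerner, Y.~Morimoto, C.-J.~Xu, \emph{Instability of the Cauchy--Kovalevskaya solution for a class of nonlinear systems}, Amer. J. Math. 132 (2010).

\bibitem{LNT} N.~Lerner, T.~Nguyen, B.~Texier, \emph{The onset of instability in first-order systems}, J. Eur. Math. Soc. 20 (2018).

\bibitem{LX} S.~Liu, Z.~Xin, \emph{Local well-posedness of the incompressible current-vortex sheet problems}, arXiv:2309.03534.

\bibitem{Me} G.~M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005).

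\bibitem{MST1} A.~Morando, P.~Secchi, P.~Trebeschi, \emph{Approximate current-vortex sheets near the onset of instability}, arXiv:1511.00811.

\bibitem{MST2} A.~Morando, P.~Secchi, P.~Trebeschi, \emph{Existence of approximate current-vortex sheets near the onset of instability}, arXiv:1601.03337.

\bibitem{MST3} A.~Morando, P.~Secchi, P.~Trebeschi, \emph{Data dependence of approximate current-vortex sheets near the onset of instability}, arXiv:1601.03674.

\bibitem{Ol} O.~A.~Oleinik, \emph{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math. 23 (1970).

\bibitem{PC} O.~Pierre, J.-F.~Coulombel, \emph{Weakly nonlinear surface waves in magnetohydrodynamics}, Asymptot. Anal. (2021).

\bibitem{Sp} J.~Speck, \emph{Finite-time degeneration of hyperbolicity without blowup for quasilinear wave equations}, Anal. PDE 10 (2017).

\bibitem{SWZ} Y.~Sun, W.~Wang, Z.~Zhang, \emph{Nonlinear stability of the current-vortex sheet to the incompressible MHD equations}, Comm. Pure Appl. Math. 71 (2018).

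\bibitem{Sy} S.~I.~Syrovatskii, \emph{The stability of tangential discontinuities in a magnetohydrodynamic medium}, Zh. Eksp. Teor. Fiz. 24 (1953).

\end{thebibliography}

\end{document}
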